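\documentclass{article}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm}
\usepackage{hyperref}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cC}{\mathcal{C}}
\DeclareMathOperator{\sgn}{sign}
\DeclareMathOperator{\spn}{span}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\newtheorem{remark}[theorem]{Remark}

\title{Optimal Linear Decision Trees for Point Location\\ in Integer Arrangements}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give linear decision trees of optimal depth for point location in hyperplane arrangements of polynomial bit size.
In this problem, we must determine the position of an unknown point $x\in\R^d$ relative to $n$ known hyperplanes by asking for the signs of linear forms at $x$.
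If the hyperplanes have $\beta$-bit integer coefficients, our deterministic tree has depth $O(d\log (n\beta))$.
Consequently, the linear decision tree complexity on $N$ real numbers is $\Theta(N^2)$ for knapsack and $\Theta(N\log N)$ for 3SUM and for sorting $X+Y$.
For arbitrary real hyperplanes, we give a deterministic tree of depth $O(d\log d\log n)$, which improves even on the known randomized bounds.
The main tool is the log-determinant potential of online spectral sparsification, of which we run one copy for every hypothesis about $x$.
\end{abstract}

\section{Introduction}
\emph{Point location} is a basic problem of computational geometry, and many combinatorial problems on real inputs are special cases of it.
Let $H$ be a set of $n\ge2$ nonzero linear forms on $\R^d$.
A \emph{linear decision tree} accesses an unknown $x\in\R^d$ by adaptively asking for $\sgn q(x)\in\{-,0,+\}$, where each \emph{query} $q$ is a linear form of its choice.
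The tree \emph{solves point location for $H$} if the answers always determine
\[
  (\sgn h(x))_{h\in H}.
\]
Its \emph{depth} is the worst-case number of queries.
Affine hyperplanes are handled by adding a coordinate.
There are at most $n^{O(d)}$ possible outputs, so the natural target is depth $O(d\log n)$.

Meyer auf der Heide~\cite{MadH84} and Meiser~\cite{Meiser93} obtained the first bounds that are polynomial in the dimension.
Ezra and Sharir~\cite{ES19} reduced the number of queries to $\tilde O(d^2\log n)$ using randomization.
Hopkins, Kane, Lovett and Mahajan~\cite{HKLM20} then gave randomized trees with $O(d\log^2 d\log n)$ queries and bounded error, or with $d\,2^{O(\sqrt{\log d\log\log d})}\log n$ expected queries and no error.
For integer coefficients of absolute value at most $W$, Kane, Lovett and Moran~\cite{KLM19} gave deterministic trees of depth $O(d\log(dW)\log n)$.
This yields $O(N\log^2N)$ for 3SUM and for sorting $X+Y$, and $O(N^2\log N)$ for knapsack.
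To our knowledge, these are the best bounds to date.

However, none of them meets the lower bound.
For knapsack, the lower bound $\Omega(N^2)$ goes back to Dobkin and Lipton~\cite{DL78} in 1978.
For general arrangements, we know of no deterministic bound that is even subquadratic in $d$.
This leaves the following question:
can a deterministic tree locate a point with $O(d\log n)$ queries?

\subsection{Our Contribution}
We answer the question affirmatively for all arrangements of polynomial bit size.
The \emph{circuit imbalance} of $H$ (see~\cite{ENV22}) is the least $\kappa\ge1$ with the following property: whenever $h\in H$ is a linear combination of linearly independent members of $H$, all coefficients have absolute value at most $\kappa$.

\begin{theorem}[Main]\label{thm:main}
For every set $H$ of $n$ linear forms on $\R^d$ with circuit imbalance $\kappa$, there is a deterministic linear decision tree (Algorithm~\ref{alg:main}) that solves point location for $H$ with depth
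\[
  O\bigl(d\log(n+\log\kappa)\bigr).
\]
In particular, if the coefficients are $\beta$-bit integers, the depth is $O(d\log(n\beta))$.
\end{theorem}

The last sentence follows from Cramer's rule, which gives $\kappa\le(d2^\beta)^d$, since we may assume $d\le n$.

\begin{remark}[Lower Bound]
The vectors $(1,j,\dots,j^{d-1})$ for $j=1,\dots,n$ have $O(d\log n)$-bit entries and define at least $(n/d)^{d-1}$ cells.
Hence the bound is tight for $d\ge2$ and $n\ge d^{1+c}$, for any constant $c>0$.
\end{remark}

\begin{corollary}[Combinatorial problems]\label{cor:apps}
On $N$ real numbers, the deterministic linear decision tree complexity is $\Theta(N^2)$ for knapsack (subset sum), $\Theta(N\log N)$ for 3SUM and for sorting $X+Y$, and $O(kN\log N)$ for $k$-SUM.
\end{corollary}

For arbitrary real coefficients we fall short of the optimal bound by a factor of $\log d$.
The bound we prove is nevertheless smaller than both randomized bounds of~\cite{HKLM20}, and it needs no randomness.

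\begin{theorem}[Real arrangements]\label{thm:real}
For every set $H$ of $n$ linear forms on $\R^d$ with $d\ge 2$, there is a deterministic linear decision tree that solves point location for $H$ with depth $O(d\log d\log n)$.
\end{theorem}

Only queries are counted in these results, and we make no claim about running time.
Our queries may be dense and have real coefficients, whereas those of~\cite{KLM19} compare two members of $H$.

\subsection{Our Techniques}
We build on the online hypergraph sparsifier of Soma, Tung and Yoshida~\cite{STY23}, which extends the online row sampling of Cohen, Musco and Pachocki~\cite{CMP20}.
That algorithm maintains a ridged matrix $L+\eta I$.
From each arriving set of vectors it inserts a combination of those with the largest ridged leverage.
The potential $\log\det(L+\eta I)$ rises with every insertion of large leverage, and its total rise is at most the dimension times a logarithm.
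So a long stream contains few informative items.

We apply this principle to queries.
We divide $\R^d$ into $(n+\log\kappa)^{O(d)}$ \emph{types}, which record the ratios $h(x)/h'(x)$ approximately.
As in the weighted majority algorithm~\cite{LW94}, we look for a query that eliminates a constant fraction of the surviving weight whatever its answer.
Such a query need not exist, because most types may agree with one guess that still has to be verified.
Verification takes $\Omega(d)$ queries, and a failed verification may remove only a constant fraction of the weight.
Paying this price repeatedly would give a depth quadratic in $d$.

To avoid it, we give each type $b$ its own ridged matrix $A_b$, whose ridge reflects the magnitudes $|h(x)|$ on $b$.
Every verified ratio is inserted into all of these matrices, and the weight of $b$ is inversely proportional to $\det A_b$.
If a guess is not yet verified, we find one ratio whose ridged leverage is large for a constant fraction of the weight simultaneously.
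Testing it either eliminates these types or doubles their determinants.
In both cases the total weight drops by a constant factor.
Each determinant can double only $O(d\log(n+\log\kappa))$ times, so no verification is wasted when the guess changes.

Theorem~\ref{thm:real} is proved in Appendix~\ref{app:real}.
There we use $O(d\log d)$ queries to find a basis that nearly maximizes the determinant after each form $h$ of a small sample is reweighted by $1/|h(x)|$.
In this basis most forms can be evaluated without cancellation.

\subsection{Related Work}
Sampling a few hyperplanes and inferring a constant fraction of the remaining signs is the common framework of~\cite{Meiser93,ES19,KLM19}, and Appendix~\ref{app:real} follows it.
Forster's transform was brought to point location by Kane, Lovett and Moran~\cite{KLM18} and is central to~\cite{HKLM20}.
Our Lemma~\ref{lem:scale} is a max-plus analogue of it.
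Splitting coordinates into levels at gaps larger than a condition number is familiar from the layered least squares method of Vavasis and Ye~\cite{VY96}.

Point location is equivalent to labeling a pool of points by an unknown halfspace using membership queries~\cite{HKLM20}.
Both theorems therefore apply to that learning problem as well.

\section{Preliminaries}

\subsection{Notations}
We identify a vector $h\in\R^d$ with the form $h(x)=\langle h,x\rangle$.
Logarithms are to base $2$, and a maximum over the empty set is $0$.
By discarding forms and passing to a subspace, we assume that no two members of $H$ are parallel and that $H$ spans $\R^d$.
Thus $d\le n$.
Two queries suffice to compare $h(x)/h'(x)$ with a constant, and three suffice to compare $|h(x)|$ with a multiple of $|h'(x)|$.

\subsection{Linear Algebra}

\begin{proposition}[Extension]\label{prop:ext}
For every $H'\subseteq H$ and $x\in\R^d$, there is $x'\in\R^d$ such that $h(x')=h(x)$ for all $h\in H'$ and
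\[
  |g(x')|\le d\kappa\max_{h\in H'}|h(x)|\qquad\forall g\in H.
\]
In particular, $|g(x)|$ obeys the same bound for every $g\in H\cap\spn H'$.
\end{proposition}
\begin{proof}
Choose a basis of $\spn H'$ inside $H'$ and extend it to a basis of $\R^d$ inside $H$.
Let $x'$ agree with $x$ on the first part and vanish on the rest, and expand $g$ in this basis.
\end{proof}

\begin{proposition}[Ridged leverage]\label{prop:det}
If $A\succ0$ and $f(v)^2\ge v^\top Av$ for some $v\ne0$, then $\det(A+ff^\top)\ge2\det A$.
\end{proposition}
\begin{proof}
The ratio of the determinants is $1+f^\top A^{-1}f$, and $f(v)^2\le(f^\top A^{-1}f)(v^\top Av)$ by Cauchy--Schwarz.
\end{proof}

\subsection{Generic Inputs}

\begin{proposition}\label{prop:generic}
If a tree of depth $D$ solves point location for all inputs outside a finite union of hyperplanes, then some tree of depth $D$ solves it for all inputs.
\end{proposition}
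\begin{proof}
Fix $v$ outside these hyperplanes and outside the zero sets of all members of $H$ and all nonzero queries.
Simulate the tree on $x+tv$ for an infinitesimal $t>0$.
Each answer is determined by $\sgn q(x)$.
The inputs $x$ that give a fixed sequence of signs form a relatively open convex set $P$, and their perturbations all reach the same leaf.
Hence each $h\in H$ is nonnegative on all of $P$ or nonpositive on all of $P$.
A linear form that is nonnegative on a relatively open convex set is either positive or identically zero there.
So $\sgn h$ is constant on $P$.
\end{proof}

From now on we assume that no nonzero form we consider vanishes at the input.

\section{Algorithm Description}
Let $m:=\max\{m_0,\,n+\lceil\log\kappa\rceil\}$, where $m_0$ is a sufficiently large absolute constant.
Thus $d\le n\le m$ and $\kappa\le2^m$.
The algorithm proceeds in rounds $t=0,1,\dots$, and we will see that it stops before round $m^2$.
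Set
\[
  \eps:=2^{1/m^7}-1\le m^{-7},\qquad \rho:=m^{-4},\qquad K:=4^m,\qquad K':=2^{11}K,\qquad G_t:=2^{3m+t}.
\]
We write $G$ for $G_t$ in the current round.
Note that $2d\kappa/K\le\rho$, that $K/G\le\eps$, and that $G^{n+2}\le2^{m^4}$ for $t\le m^2$.

\subsection{Types and Weights}
Let $\Lambda:=\{(1+\eps)^j:|j|\le m^{11}\}$, which contains every power of two between $2^{-m^4}$ and $2^{m^4}$.
The \emph{buckets} are the components of $\R\setminus(\{0\}\cup\Lambda\cup-\Lambda)$.
The \emph{types} are the open cells of the arrangement of all forms $h$ and $h\pm\lambda h'$ with distinct $h,h'\in H$ and $\lambda\in\Lambda$.
There are $m^{O(d)}$ types.
On a type, each $h$ has constant sign and each ratio $h/h'$ stays in one bucket.
In particular, an inequality $|h|\ge\lambda|h'|$ with $\lambda\in\Lambda$ holds on all of a type if it holds at one of its points.

Let $V$ be the set of points that lie in some type and are consistent with all answers so far.
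A type is \emph{alive} if it meets $V$.
The algorithm keeps a set $\cM$ of unordered \emph{measured pairs} and a set $\cS$ of ordered \emph{separated pairs} of members of $H$.
Both are initially empty and only grow.

Fix a point $x_b$ in every type $b$, and define
\[
  a_h:=\frac{h}{h(x_b)},\qquad M_b:=\sum_{h\in H}a_ha_h^\top,\qquad
  A_b:=m^{-5}M_b+\sum_{\{h,h'\}\in\cM}(a_h-a_{h'})(a_h-a_{h'})^\top .
\]
A \emph{gap} of $b$ is a nonempty proper subset $D\subset H$ such that $|g|>K'|g'|$ on $b$ for all $g\in D$ and $g'\notin D$.
The gap is \emph{covered} if some $(h,h')\in\cS$ has $h\in D$ and $h'\notin D$ and satisfies, on $b$,
\[
  |h|\le4|g|\quad\forall g\in D,\qquad |g'|\le4|h'|\quad\forall g'\notin D.
\]
The \emph{potential} of $b$ is
\[
  \Phi_b:=\log\det A_b-\log\det(m^{-5}M_b)+\#\{\text{covered gaps of }b\}.
\]
It never decreases.
An alive type has \emph{weight} $2^{-\Phi_b}$, and $Z$ denotes the total weight of the alive types.
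The \emph{mass} of a set of alive types is its weight divided by $Z$.

\subsection{Levels}
Suppose that, in the current round, every ratio $h/h'$ lies in one bucket for a set of types of mass at least $0.9$.
We call this bucket \emph{typical}.
Any nine ratios then lie in their typical buckets simultaneously on some alive type.
We use this fact to combine statements about a few typical values.

Write $h\succ h'$ if typically $|h/h'|>1$.
This is a total order on $H$, since a cycle of length three would be realized on a type.
Cut the order between consecutive forms $h\succ h'$ whenever typically $|h/h'|>G$.
The pieces $L_1\succ\dots\succ L_\ell$ are the \emph{levels}, and $U_i:=L_{i+1}\cup\dots\cup L_\ell$.
Combining four ratios shows that
\begin{equation}\label{eq:cross}
  \text{typically } |h/h'|>G\quad\text{whenever } h\in L_i \text{ and } h'\in U_i.
\end{equation}

Let $r_i$ be the last form of $L_i$.
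By induction along the level, combining three ratios at each step, typically $1\le|h/r_i|\le G^n$ for $h\in L_i$.
So for $h\neq r_i$ the typical bucket of $h/r_i$ has the form $\sigma_h\cdot(1,1+\eps)$ with $1\le|\sigma_h|\le G^n$.
Put $\sigma_{r_i}:=1$ and $y_h:=h/\sigma_h$, and let $p_i\in L_i$ maximize $|\sigma_h|$.

A point $x$ \emph{fits level $i$ within $\gamma$} if
\[
  |y_h(x)-r_i(x)|\le\gamma|r_i(x)|\quad\forall h\in L_i,\qquad K|h(x)|\le\gamma|r_i(x)|\quad\forall h\in U_i.
\]
When $\gamma$ is omitted we mean $\gamma=1/2$.
At a point that fits level $i$ we have
\begin{equation}\label{eq:fit}
  \tfrac12|\sigma_h||r_i|\le|h|\le\tfrac32|\sigma_h||r_i|\quad(h\in L_i),\qquad
  \max_{h\in L_i\cup U_i}|h|\le3|p_i|,\qquad
  \min_{h\in L_i}|h|\ge K\max_{h\in U_i}|h|.
\end{equation}

A level can lack verification in two ways.
\begin{itemize}
\item Level $1$ is always \emph{secured}.
Level $i\ge2$ is secured if some $(h,h')\in\cS$ has $h\in L_{i-1}$, $h'\in L_i$, $|\sigma_h|\le8$ and $|\sigma_{h'}|\ge|\sigma_{p_i}|/12$.
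\item Level $i$ is \emph{loose} if there are a \emph{witness} $v\in\R^d$ and consecutive forms $g,g'\in L_i$ such that
\begin{enumerate}
\item[(i)] $h(v)=0$ for all $h\in U_i$, and $\max_{h\in L_i}|y_h(v)|=1$;
\item[(ii)] $|y_h(v)-y_{h'}(v)|\le m^{-3}$ for every measured pair $\{h,h'\}\subseteq L_i$;
\item[(iii)] $|y_g(v)-y_{g'}(v)|>1/(8m)$.
\end{enumerate}
\end{itemize}

\begin{algorithm}[ht]\caption{Point Location}\label{alg:main}
\textbf{Input:} query access to $x\in\R^d$.\\
\textbf{Initialization:} $\cM=\cS=\emptyset$.\\
\textbf{For} $t=0,1,\dots$
\begin{enumerate}
\item If some ratio $h/h'$ has no bucket of mass at least $0.9$, compare it with a bucket endpoint that has mass at least $1/20$ on each side, and end the round.
\item Form the levels. Let $i$ be the first level that is loose or not secured. If there is none, query $r_1,\dots,r_\ell$, output $\sgn h(x)=\sgn(\sigma_hr_j(x))$ for all $j$ and $h\in L_j$, and stop.
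\item If alternative (a) of Lemma~\ref{lem:split} holds for level $i$, perform its test and end the round.
\item If level $i$ is not secured, test whether $|r_{i-1}(x)|>K'|p_i(x)|$. If so, add $(r_{i-1},p_i)$ to $\cS$. End the round in either case.
\item Otherwise, take $g,g'$ from the definition of a loose level and test whether $|y_g(x)/y_{g'}(x)-1|<3\rho$. If so, add $\{g,g'\}$ to $\cM$.
\end{enumerate}
\end{algorithm}

The endpoint in Step~1 exists: take the right endpoint of the first bucket at which the cumulative mass reaches $1/20$.
Every round except the last uses at most three queries.

\section{Analyzing the Correctness}
In this section we show that verified levels determine all signs.
We first relate the measurements of earlier rounds to the current levels.

\begin{lemma}[Measured pairs]\label{lem:measured}
Both members of a measured pair $\{g,g'\}$ lie in the same current level, and $|y_g/y_{g'}-1|\le8\rho$ on $V$.
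\end{lemma}
\begin{proof}
Suppose the pair was measured in round $s<t$, and let $\theta$ be the value of $\sigma_g/\sigma_{g'}$ in that round.
The forms were consecutive in a level.
Combining three typical ratios of that round gives $|\theta|^{\pm1}\le(1+\eps)G_s$.
On $V$ we have $(g/g')/\theta\in[1-3\rho,1+3\rho]$, and hence $|g/g'|^{\pm1}\le2G_s\le G_t$.
By~\eqref{eq:cross}, the two forms lie in one level in round $t$.

Combining two typical ratios of round $t$, we find a point of $V$ where $y_g/y_{g'}$ is within a factor $1+\eps$ of $1$.
On $V$ this ratio varies by a factor of at most $(1+3\rho)/(1-3\rho)$, and the claim follows.
\end{proof}

Write $\mu_i(x):=\max_{h\in L_i}|y_h(x)|$.

\begin{lemma}[Propagation]\label{lem:climb}
Let $x\in V$.
\begin{enumerate}
\item[(a)] If level $i$ is not loose and $\max_{h\in U_i}|h(x)|\le\mu_i(x)/(4K)$, then $x$ fits level $i$.
\item[(b)] If $x$ fits level $i$, levels $1,\dots,i$ are secured, and none of the levels $1,\dots,i-1$ is loose, then $x$ fits levels $1,\dots,i$.
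\end{enumerate}
\end{lemma}
\begin{proof}
(a) Let $\mu:=\mu_i(x)$.
Take $x'$ from Proposition~\ref{prop:ext} with $H'=U_i$, and let $v:=x-x'$.
Every form in $U_i$ vanishes at $v$.
Since $|\sigma_h|\ge1$, we have $|y_h(v)-y_h(x)|\le d\kappa\mu/(4K)\le\rho\mu$ for $h\in L_i$.
By Lemma~\ref{lem:measured}, every measured pair in $L_i$ satisfies
\[
  |y_h(v)-y_{h'}(v)|\le10\rho\mu\le m^{-3}\mu_i(v).
\]
So $v/\mu_i(v)$ satisfies (i) and (ii), and therefore violates (iii) for every consecutive pair.
Summing along the level gives $|y_h(v)-r_i(v)|\le\mu_i(v)/8$ for all $h\in L_i$.
Thus $|y_h(x)-r_i(x)|\le\mu/7$ and $|r_i(x)|\ge6\mu/7$.
Together with the hypothesis on $U_i$, this shows that $x$ fits level $i$.

(b) Let $i\ge2$, and let $(h,h')$ secure level $i$.
Since $|h|>K'|h'|$ on $V$, \eqref{eq:fit} gives, at $x$,
\[
  \max_{g\in U_{i-1}}|g|\le\tfrac32|\sigma_{p_i}||r_i|\le36|h'|\le\frac{36|h|}{K'}\le\frac{288\mu_{i-1}}{K'}\le\frac{\mu_{i-1}}{4K}.
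\]
By (a), $x$ fits level $i-1$.
Now continue upward.
\end{proof}

\begin{lemma}[Correctness]\label{lem:correct}
If Algorithm~\ref{alg:main} stops, then its output is correct and its last round uses at most $d$ queries.
\end{lemma}
\begin{proof}
As $U_\ell=\emptyset$, Lemma~\ref{lem:climb} shows that the input fits level $\ell$, and then all levels.
So $h(x)$ has the sign of $\sigma_hr_j(x)$ for $h\in L_j$.
By~\eqref{eq:fit} and Proposition~\ref{prop:ext}, $r_j\notin\spn U_j$.
Hence $r_1,\dots,r_\ell$ are linearly independent, and $\ell\le d$.
\end{proof}

\section{Bounding the Depth}
We show that $Z$ drops by a constant factor in each round.
A typical bucket describes only a single ratio, and a type may deviate on a few ratios of its own.
The first lemma shows that either such deviations yield a balanced test, or many types agree on a whole level.

\begin{lemma}[Split or agree]\label{lem:split}
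For every level $i$, one of the following holds.
\begin{enumerate}
\item[(a)] There is a test with two queries, each outcome of which eliminates types of mass at least $1/20$.
\item[(b)] There is a set $\cC$ of alive types of mass at least $1/2$, all of whose points fit level $i$ within $\rho$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $Y(x)$ be the vector with coordinates $Y_h=y_h(x)$ for $h\in L_i$ and $Y_h=Kh(x)$ for $h\in U_i$.
Put $u(x):=Y(x)/\|Y(x)\|_2$ and $u_b:=u(x_b)$.
We first claim that
\begin{equation}\label{eq:narrow}
  \|u(x)-u_b\|_2\le\delta:=2\eps\sqrt m\qquad\forall x\in b.
\end{equation}
Let $h^*$ index a coordinate of $Y(x_b)$ with the largest absolute value.
For any other $h$, we have $|Y_h/Y_{h^*}|=c\,|h/h^*|$ with a constant $c\in[G^{-n-1},G^{n+1}]$.
Thus $|h/h^*|\le G^{n+1}$ at $x_b$.
Consequently, either $|h/h^*|$ varies on $b$ by a factor of at most $1+\eps$, or it stays below $G^{-n-2}$ and then $|Y_h/Y_{h^*}|\le1/G\le\eps$.
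Signs are constant on $b$.
So each coordinate of $Y/|Y_{h^*}|$ differs by at most $\eps$ from its value at $x_b$.
This vector has norm at least $1$, and~\eqref{eq:narrow} follows.

Call types $a,b$ \emph{near} if the lines spanned by $u_a$ and $u_b$ form an angle of at most $\rho_0:=m^{-5}$.

\emph{Case 1: for some $a$, the set $\cC$ of alive types near $a$ has mass at least $1/2$.}
Let $e_h=1$ on $L_i$ and $e_h=0$ on $U_i$, and write $r=r_i$.
For each $h\ne r$, some $b\in\cC$ has $h/r$ in its typical bucket.
For this $b$ we have $|(u_b)_h-e_h(u_b)_r|\le\eps$, using~\eqref{eq:cross} when $h\in U_i$.
If $x$ lies in any type of $\cC$, then $u(x)$ is within $2\rho_0+\delta\le3\rho_0$ of $\pm u_b$.
Therefore
\[
  |u_h(x)-e_hu_r(x)|\le7\rho_0\qquad\forall h\in L_i\cup U_i.
\]
Some coordinate of $u(x)$ has absolute value at least $m^{-1/2}$, so $|u_r(x)|\ge m^{-1/2}/2$.
Since $14\sqrt m\rho_0\le\rho$, alternative (b) holds.

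\emph{Case 2: there is no such $a$.}
Then two types drawn independently according to mass fail to be near with probability at least $1/2$.
Let $\xi,\xi'$ be independent standard Gaussian vectors, and put $R(x):=\langle\xi,Y(x)\rangle/\langle\xi',Y(x)\rangle$.
Let $I_b$ be the smallest closed interval containing $R(b)$, with $I_b=\R$ if the denominator vanishes somewhere on $b$.

Fix $a,b$ that are not near, with angle $\phi>\rho_0$.
The quantity
\[
  \Delta:=\langle\xi,u_a\rangle\langle\xi',u_b\rangle-\langle\xi,u_b\rangle\langle\xi',u_a\rangle
\]
is distributed as $\sin\phi$ times the determinant of a $2\times2$ standard Gaussian matrix.
Hence, for a small absolute constant $c>0$, the following all hold with probability at least $1/2$:
\begin{itemize}
\item $|\Delta|\ge c\rho_0$ and $\|\xi\|_2,\|\xi'\|_2\le\sqrt m/c$;
\item the four inner products in $\Delta$ have absolute values in $[c,1/c]$.
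\end{itemize}
On this event $|R(x_a)-R(x_b)|\ge c^3m^{-5}$.
By~\eqref{eq:narrow}, $R$ varies by only $O(\sqrt m\delta)=O(m^{-6})$ on each of the two types.
So $I_a\cap I_b=\emptyset$.

By averaging and symmetry, we can fix $\xi,\xi'$ such that $\Pr_{a,b}[\sup I_a<\inf I_b]\ge1/8$.
Let $\alpha$ be the least number with $\Pr_a[\sup I_a\le\alpha]\ge1/20$.
If $\sup I_a<\inf I_b$, then $\sup I_a<\alpha$ or $\inf I_b>\alpha$.
Thus $\Pr_b[\inf I_b>\alpha]\ge1/8-1/20>1/20$.
Testing whether $R(x)>\alpha$ gives (a).
\end{proof}

\begin{proposition}[Potential Increase]\label{prop:increase}
In a round that performs the test of Step~4 or Step~5, there is a set of types of mass at least $0.4$ with the following property.
If the test fails, all of them are eliminated.
If it succeeds, the potential of each of them increases by at least $1$.
\end{proposition}
\begin{proof}
Let $\cC$ be as in Lemma~\ref{lem:split}(b).
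By the choice of $i$, all earlier levels are secured and not loose.

\emph{Step 4.}
Consider the types $b\in\cC$ on which $r_{i-1}/p_i$ lies in its typical bucket.
They have mass at least $0.4$.
By~\eqref{eq:cross} they satisfy $|r_{i-1}|>G|p_i|$, so a failed test eliminates them.

Fix such a type $b$ and a point $x\in b\cap V$.
At $x$,
\[
  \max_{g\in U_{i-1}}|g|\le3|p_i|\le3|r_{i-1}|/G\le\mu_{i-1}/(4K).
\]
By Lemma~\ref{lem:climb}, $x$ fits levels $1,\dots,i$.
Let $D:=L_1\cup\dots\cup L_{i-1}$.
By~\eqref{eq:fit}, at $x$ we have $|g|\ge|r_{i-1}|/2$ for $g\in D$ and $|g'|\le3|p_i|$ for $g'\notin D$.
As $G/6>K'$, the set $D$ is a gap of $b$, and it is covered once $(r_{i-1},p_i)$ enters $\cS$.

It remains to see that $D$ was not already covered, say by $(h,h')$.
At $x$ we would have $|h|\le4|r_{i-1}|$ and $|p_i|\le4|h'|$.
By~\eqref{eq:fit}, the first inequality forces $h\in L_{i-1}$ and $|\sigma_h|\le8$.
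The second forces $h'\in L_i$ and $|\sigma_{h'}|\ge|\sigma_{p_i}|/12$.
Then level $i$ would be secured, a contradiction.

\emph{Step 5.}
Every point of every $b\in\cC$ passes the test, since $2\rho/(1-\rho)<3\rho$.
So a failed test eliminates $\cC$.

Let $v$ be the witness.
By Proposition~\ref{prop:ext} with $H'=L_i\cup U_i$, we may assume that $|h(v)|\le d\kappa|\sigma_{p_i}|$ for all $h\in H$.
Fix $b\in\cC$.
Multiplying $x_b$ by a nonzero scalar changes neither the ratios nor $\Phi_b$, so we may assume $r_i(x_b)=1$.
We estimate $a_h(v)=h(v)/h(x_b)$ in three cases.
\begin{itemize}
\item If $h\in U_i$, then $a_h(v)=0$.
\item If $h\in L_i$, then $|y_h(x_b)-1|\le\rho$, and so $|a_h(v)-y_h(v)|\le2\rho$.
\item Let $h$ lie in an earlier level.
Level $i$ is secured, so by Lemma~\ref{lem:climb}(b) a point of $b\cap V$ fits levels $1,\dots,i$.
Hence $|h|\ge K|p_i|$ at that point, and therefore on all of $b$.
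Since $|p_i(x_b)|\ge|\sigma_{p_i}|/2$, we get $|a_h(v)|\le2d\kappa/K\le\rho$.
\end{itemize}
By Lemma~\ref{lem:measured}, each measured pair lies within one level.
With (ii), it follows that $|a_h(v)-a_{h'}(v)|\le m^{-3}+4\rho\le2m^{-3}$ for all $\{h,h'\}\in\cM$.
Thus
\[
  v^\top A_bv\le m^{-5}\cdot4n+\binom n2\cdot4m^{-6}\le6m^{-4}.
\]
On the other hand, (iii) gives $|a_g(v)-a_{g'}(v)|\ge1/(8m)-4\rho\ge1/(9m)$.
In particular, $\{g,g'\}\notin\cM$.
By Proposition~\ref{prop:det}, adding this pair to $\cM$ at least doubles $\det A_b$.
\end{proof}

\begin{lemma}[Number of rounds]\label{lem:rounds}
Algorithm~\ref{alg:main} stops within $O(d\log m)$ rounds.
\end{lemma}
\begin{proof}
Since $(a_h-a_{h'})(a_h-a_{h'})^\top\preceq2a_ha_h^\top+2a_{h'}a_{h'}^\top$, we have $A_b\preceq(m^{-5}+2m)M_b$.
The gaps of a type are nested.
By Proposition~\ref{prop:ext}, no member of a gap $D$ lies in $\spn(H\setminus D)$.
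So these spans form a strictly monotone chain, and a type has at most $d$ gaps.
Hence, at all times,
\[
  0\le\Phi_b\le d\log(1+2m^6)+d .
\]
Initially $Z$ is the number of types, which is $m^{O(d)}$.
The type of the input stays alive, so $Z\ge m^{-O(d)}$ throughout.
A round that ends in Step~1 or Step~3 multiplies $Z$ by at most $0.95$.
By Proposition~\ref{prop:increase}, any other round except the last multiplies it by at most $0.8$.

These statements hold for all rounds $t\le m^2$, and they allow only $O(d\log m)$ rounds.
As $d\le m$ and $m\ge m_0$, this is less than $m^2$.
\end{proof}

Theorem~\ref{thm:main} now follows from Lemmas~\ref{lem:correct} and~\ref{lem:rounds} and Proposition~\ref{prop:generic}.

\paragraph{Proof of Corollary~\ref{cor:apps}.}
In each problem, the answer is determined by the signs of forms with coefficients in $\{0,\pm1\}$ in dimension $O(N)$.
The number of forms is at most $2^N$ for knapsack, $N^k$ for $k$-SUM, and $N^4$ for sorting $X+Y$.
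Theorem~\ref{thm:main} gives the upper bounds.
The lower bound for knapsack is from~\cite{DL78}.
Sorting $X+Y$ contains sorting, and 3SUM contains set disjointness, which requires depth $\Omega(N\log N)$~\cite{BenOr83}.
\qed

\section{Conclusion}
We determined the linear decision tree complexity of point location for arrangements of polynomial bit size, and with it that of knapsack, 3SUM and sorting $X+Y$.
For real arrangements we determined it up to a factor of $\log d$.
Two questions remain.

\begin{question}
Does every real arrangement admit a tree of depth $O(d\log n)$, with no dependence on $\kappa$?
\end{question}

\begin{question}
Can 3SUM be solved with $O(N\log N)$ queries, each involving only a constant number of inputs?
\end{question}

\appendix

\section{Proof of Theorem~\ref{thm:real}}\label{app:real}
Let $U\subseteq H$ be the set of forms whose signs are still unknown.
We show how to halve $U$ with $O(d\log d)$ queries.
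A linearly independent set $B$ is \emph{stable for $h$ at $x$} if $h=\sum_{b\in B}\alpha_bb$ for some coefficients with
\[
  \sum_{b\in B}|\alpha_bb(x)|\le4d\,|h(x)|.
\]
We will find a set $B$ that is stable for most of $U$, and then evaluate these forms.

\subsection{Comparing Positive Forms}

\begin{lemma}\label{lem:cluster}
Let $y_1,\dots,y_s$ be forms known to be positive at $x$, let $0<\delta\le1/2$, and let $\Theta\ge2$.
We can maintain numbers $\hat y_j>0$ and a partition of $\{1,\dots,s\}$ into \emph{clusters}, which only merge, with the following properties.
\begin{itemize}
\item For each cluster $C$ there is an unknown $t_C>0$ with $t_C\hat y_j\le y_j(x)\le(1+\delta)t_C\hat y_j$ for all $j\in C$.
\item On a \emph{request}, which is a nonzero vector $c\in\R^s_{\ge0}$, we return a cluster $C$ with
\[
  \sum_{j\notin C}c_jy_j(x)\le\Theta^{-1}\max_{j\in C}c_jy_j(x).
\]
\end{itemize}
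Any $k$ requests cost $O((k+s)\log(s\delta^{-1}\log\Theta))$ queries in total.
\end{lemma}
\begin{proof}
Start with singletons, and let $\delta':=\delta/(2s)$.
We maintain that $y_j(x)/\hat y_j$ varies over each cluster $C$ by a factor of at most $(1+\delta')^{|C|-1}\le1+\delta$.

Given $c$, let $T_C:=\sum_{j\in C}c_jy_j(x)$.
Split the list of clusters into two halves, keep the half with the larger sum, and repeat.
After $\lceil\log s\rceil$ queries we have a cluster $C$ that carries at least a $1/(2s)$ fraction of the total.
If the other clusters sum to at most $T_C/(s\Theta)$, return $C$.

Otherwise, apply the same bisection to the other clusters.
This finds $C'$ with $T_{C'}/T_C\in[1/(2s^2\Theta),\,2s]$.
Binary search on a geometric grid determines this ratio within a factor $1+\delta'$, using $O(\log(s\delta^{-1}\log\Theta))$ queries.
Now $T_C/\sum_{j\in C}c_j\hat y_j$ is a weighted average of the values $y_j(x)/\hat y_j$ on $C$, and likewise for $C'$.
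Rescale $\hat y$ on $C'$ so that the two averages agree within a factor $1+\delta'$, and merge the clusters.
This preserves the invariant.
Then restart the request.
There are fewer than $s$ merges in total.
\end{proof}

\subsection{Finding a Stable Basis}

\begin{lemma}\label{lem:basis}
Let $S\subseteq H$ have $s=O(d)$ elements.
With $O(d\log d)$ queries we can find the signs of all forms in $S$ and an independent set $B\subseteq S$ that is stable at $x$ for all of them.
\end{lemma}
\begin{proof}
Query the signs, and apply Lemma~\ref{lem:cluster} to the forms $y_h:=\sgn(h(x))\,h$ for $h\in S$.
We use $\delta:=1/4$ and $\Theta:=4d^2P$, where $P:=(2d)^s$.
There will be at most $2s$ requests, so the cost is $O(d\log d)$.

Insert the forms of $S$ one at a time into an independent set.
When an insertion creates a dependency $\sum_g\lambda_gg=0$, request $(|\lambda_g|)_g$.
Delete the member of the returned cluster that maximizes $|\lambda_g|\hat y_g$.
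Its term $|\lambda_gg(x)|$ is at least half of the largest term.
So, after every form $h$ is normalized to $h/|h(x)|$, the deleted form is a combination of the remaining ones with coefficients of total absolute value at most $2d$.
At the end we have a basis $B_0$ of $\spn S$ in which every $h=\sum_b\alpha_bb\in S$ satisfies $\sum_b|\alpha_bb(x)|\le P|h(x)|$.

Next, for each $h\in S\setminus B_0$, make the request given by the dependency $h-\sum_b\alpha_bb=0$.
Each term outside the returned cluster is at most $P|h(x)|/\Theta=|h(x)|/(4d^2)$.
In particular, this cluster contains $h$.

Using the final clusters, put $\bar y_h:=t_C\hat y_h$ for $h\in C$.
Let $z_h$ be the coordinate vector of $h/\bar y_h$ in the basis $(b/\bar y_b)_{b\in B_0}$.
Its entries $\alpha_b\bar y_b/\bar y_h$ are known exactly when $b$ lies in the cluster of $h$.
The other entries have absolute value at most $1/(2d^2)$.
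Replace those by zero, and call the resulting known vector $z_h'$.

Choose $B\subseteq S$ with $|B|=|B_0|$ to maximize $|\det F'|$, where $F':=(z_b')_{b\in B}$.
By Cramer's rule, $\|F'^{-1}z_h'\|_\infty\le1$ for all $h\in S$.
The vectors $z_h'$ include the standard basis, so all entries of $F'^{-1}$ are at most $1$ in absolute value.
For $F:=(z_b)_{b\in B}$, this gives
\[
  \|F'^{-1}F-I\|_{\infty\to\infty}\le1/2,\qquad \|F'^{-1}z_h\|_\infty\le3/2.
\]
Hence $F$ is invertible and $\|F^{-1}z_h\|_\infty\le3$.
In the expansion of $h$ in $B$, every term therefore has absolute value at most $3(1+\delta)|h(x)|\le4|h(x)|$ at $x$.
\end{proof}

\subsection{Choosing the Sample}

\begin{lemma}\label{lem:net}
There is a set $S\subseteq U$ of size $O(d)$ with the following property.
For every $x$, every independent $B\subseteq S$ that is stable at $x$ for all of $S$ is stable at $x$ for at least $3/4$ of $U$.
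\end{lemma}
\begin{proof}
We use the double sampling argument of~\cite{HW87}.
Draw $2s$ independent uniform elements of $U$, and let $S$ consist of the first $s$.
Suppose the property fails for some $(B,x)$, and mark the positions whose forms $B$ is not stable for.
No position in the first half is marked.
With conditional probability at least $1/2$, at least $s/8$ positions in the second half are marked.

We count the possible marked sets for a fixed double sample.
There are at most $(2es/d)^d$ choices for the positions of $B$, and at most $2^d$ choices of signs $\tau_b$ with $|b(x)|=\tau_bb(x)$.
Given these, a form outside $\spn B$ is always marked.
For $h\in\spn B$, the mark is determined by the signs of the two linear forms $\sum_b|\alpha_b|\tau_bb\pm4dh$.
At most $4s$ linear forms on $\R^d$ have $(O(s/d))^d$ sign patterns.
So there are $(O(s/d))^{2d}$ possible marked sets.

Swap positions $j$ and $s+j$ independently at random, which preserves the distribution.
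A fixed set of at least $s/8$ positions lands entirely in the second half with probability at most $2^{-s/8}$.
The failure probability is thus at most $2\,(O(s/d))^{2d}\,2^{-s/8}$.
This is less than $1$ when $s$ is a sufficiently large multiple of $d$.
\end{proof}

\subsection{Evaluating the Forms}
For $h\in\spn B$, write $h=\sum_{b\in B}\alpha_{hb}b$.
The \emph{support} of $h$ is the set of $b$ with $\alpha_{hb}\neq0$.

\begin{lemma}\label{lem:scale}
Let $R\subseteq H\cap\spn B$ be nonempty.
There are a nonempty set $J\subseteq B$ and numbers $\theta_b>0$ for $b\in J$ with the following property.
For every $j\in J$, at least $|R|/d$ forms $h\in R$ are supported in $J$ and satisfy $|\alpha_{hj}|\theta_j=\max_{b\in J}|\alpha_{hb}|\theta_b$.
\end{lemma}
\begin{proof}
Let $R_J$ be the set of forms in $R$ that are supported in $J$.
Choose an inclusion-minimal nonempty $J$ with $\nu:=|R_J|/|J|\ge|R|/d$.
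One exists because $J=B$ satisfies the inequality.
By minimality, every nonempty proper subset $J'\subset J$ meets the supports of more than $\nu|J'|$ forms of $R_J$.
Consider the convex function
\[
  \psi(w):=\sum_{h\in R_J}\ \max_{b:\,\alpha_{hb}\ne0}\bigl(\log|\alpha_{hb}|+w_b\bigr)-\nu\sum_{b\in J}w_b,\qquad w\in\R^J .
\]
It is invariant under adding a constant to all coordinates.
Integrating the preceding inequality over the sets $J'=\{b:w_b>u\}$ shows that $\psi(w)\ge c\,(\max w-\min w)-c'$ for some $c>0$ and $c'$.
So $\psi$ has a minimizer $w$.
Its right derivative in $w_j$ is nonnegative there, which means that $j$ attains the maximum for at least $\nu$ forms.
Take $\theta_b:=2^{w_b}$.
\end{proof}

\begin{lemma}\label{lem:decide}
Suppose the signs of the forms in $B$ are known.
With $O(d\log d)$ queries we can find the signs of all but at most $|U|/4$ of the forms in $U$ for which $B$ is stable at $x$.
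\end{lemma}
\begin{proof}
Apply Lemma~\ref{lem:cluster} afresh to the forms $y_b:=\sgn(b(x))\,b$ for $b\in B$, with $\delta:=1/(100d)$ and $\Theta:=200d$.
Start with $R:=U\cap\spn B$, and repeat the following step $2d$ times or until $R$ is empty.

Take $J$ and $\theta$ from Lemma~\ref{lem:scale}.
Request the vector $c$ with $c_b=1/\theta_b$ on $J$ and $c_b=0$ elsewhere.
Let $C$ be the returned cluster, and let $j\in C$ maximize $c_j\hat y_j$.
Remove from $R$ the forms that Lemma~\ref{lem:scale} provides for $j$.
For each such $h$, put $\Sigma:=\sum_b|\alpha_{hb}|y_b(x)$.
Then
\[
  \sum_{b\notin C}|\alpha_{hb}|y_b(x)\le|\alpha_{hj}|\theta_j\sum_{b\notin C}c_by_b(x)\le\frac{1+\delta}{\Theta}|\alpha_{hj}|y_j(x)\le\frac{\Sigma}{100d}.
\]
Hence the known numbers
\[
  \hat h:=\sum_{b\in C}\alpha_{hb}\sgn(b(x))\,\hat y_b,\qquad \hat\Sigma:=\sum_{b\in C}|\alpha_{hb}|\hat y_b
\]
satisfy $|h(x)-t_C\hat h|\le\Sigma/(50d)$ and $0.98\,\Sigma\le t_C\hat\Sigma\le\Sigma$.
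If $|\hat h|\ge\hat\Sigma/(8d)$, then $h(x)$ has the sign of $\hat h$, and we record it.
This condition holds whenever $B$ is stable for $h$, because then $|h(x)|\ge\Sigma/(4d)$.

Each step removes at least a $1/d$ fraction of $R$.
So at most $e^{-2}|U|\le|U|/4$ forms are never examined.
\end{proof}

\subsection{Conclusion}
Choose $S$ by Lemma~\ref{lem:net}, which takes no queries.
Lemma~\ref{lem:basis} finds a set $B$ that is stable at $x$ for all of $S$, and hence for at least $3/4$ of $U$.
Lemma~\ref{lem:decide} then determines the signs of at least half of $U$.
One such phase costs $O(d\log d)$ queries, and $U$ is empty after at most $1+\log n$ phases.
Proposition~\ref{prop:generic} extends the tree to all inputs, which proves Theorem~\ref{thm:real}.
\qed

\end{document}
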